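\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\boG}{{\mathbf G}}
\newcommand{\boN}{{\mathbf N}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\tU}{\widetilde{U}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\ep}{\varepsilon}
\newcommand{\IH}{\text{\rm IH}}
\newcommand{\End}{\text{\rm End}}
\newcommand{\Sp}{\text{\rm Sp}}
\newcommand{\GL}{\text{\rm GL}}
\newcommand{\van}{\text{\rm van}}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}}
\newcommand{\sect}[1]{\par\bigskip\bigskip\centerline{\bf #1}\par\bigskip\noindent}
\newcommand{\pf}{\par\medskip\noindent{\it Proof.} }

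\begin{document}
\title[Arithmetic monodromy with local coefficients]
{Arithmetic monodromy of hypersurface sections\\
with coefficients in a local system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Take a polarizable variation of integral Hodge structure on a
smooth open part of a projective variety of dimension at least
two. We show that the monodromy group on the intersection
cohomology of the hypersurface sections of any degree $d\ge 5$,
with these coefficients, is arithmetic. This holds even if the
monodromy of the given variation is thin. We deduce it from a
description of the group generated by the Picard-Lefschetz
transformations on the universal cover, as an elementary unitary
group over the integral group ring of the fundamental group.
\end{abstract}
\maketitle

\centerline{\bf Introduction}

\bigskip\noindent
By the theory of Picard and Lefschetz, the monodromy of the smooth
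hypersurfaces of a given degree in a projective space is generated
by the reflections or transvections in the vanishing cycles.
These are known to generate an arithmetic group. One often has to
take cohomology with coefficients in a local system, for instance
when a family of varieties is restricted to the hypersurface
sections of its base. The monodromy then depends on that of the
local system, which need not be arithmetic, and one may ask what
remains of the classical result.

To fix the setting, let $Y\subset\bP^{N}$ be an irreducible complex
projective variety of dimension $n=m+1\ge2$, and $U$ a smooth dense
Zariski open subset. Let $L$ be the $\bQ$-local system underlying a
polarizable variation of $\bZ$-Hodge structure on $U$. For a general
hypersurface section $X$ of degree $d$, let
$$
\Gamma_{L}\subset\GL(\IH^{m}(X,L))
$$
be the monodromy group of the family of all such sections. (In the
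other degrees the monodromy is trivial by the weak Lefschetz theorem
and duality.) It preserves a lattice. It is called {\it arithmetic}
if it has finite index in the integral points of its Zariski closure,
and {\it thin} otherwise. P.~Griffiths and W.~Schmid \cite{GS} asked
whether monodromy groups are arithmetic. This is false for arbitrary
families, see \cite{BT}, \cite{DM}, \cite{No}. For hypersurface
sections their question is the following.

\head{0.1.~Problem.}
Is $\Gamma_{L}$ arithmetic when $d$ is sufficiently large?

\medskip
For constant coefficients, A.~Beauville applied the work of
W.~Ebeling \cite{Eb1} and W.~Janssen \cite{Ja} on vanishing lattices,
and obtained

\head{0.2.~Theorem} \cite{Be}.
{\it If $Y=U=\bP^{n}$ and $L=\bQ$, then $\Gamma_{L}$ has finite index
in the isometry group of the primitive lattice.}

\medskip
In fact he determined the group. For nonconstant coefficients,
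irreducibility follows from the Radon transform \cite{Br}, and the
Zariski closure has been computed for many families of this kind by
N.~Katz \cite{Ka}. Neither decides arithmeticity. The latter is known
for various families of finite covers of curves, see \cite{AC},
\cite{GLLM}, \cite{Lo}, \cite{Ve2}, where the coefficients have finite
monodromy. The theory of vanishing lattices does not apply directly
to a general $L$, because a node contributes a whole stalk of $L$ to
the vanishing cohomology. We solve Problem (0.1) with a bound which
is independent of $Y$ and $L$.

\head{0.3.~Theorem.}
{\it If $d\ge5$, then $\Gamma_{L}$ is arithmetic.}

\medskip
There is no restriction on the singularities of $Y$, on the rank of
$L$, or on its monodromy group. The identity component of the Zariski
closure is the product of classical groups described in (4.4). The
assertion is false for $d=1$, see (4.6). We do not know whether $5$
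is the best bound.

Theorem (0.3) comes from an exact result which treats all local
systems at once. Let $\pi=\pi_{1}(U)$, and $R=\bZ[\pi]$ with the
involution $\bar\gamma=\gamma^{-1}$. Let $\tX$ be the inverse image
of $X\cap U$ in the universal cover of $U$, and put
$$
H=H_{m}(\tX,\bZ),\qquad \ep=(-1)^{m}.
$$
(If $U=Y$ is a threefold, then $H=\pi_{2}(X)$.) This is a right
$R$-module with an $\ep$-hermitian intersection form $h$. Let
$\Gamma$ be its monodromy group, $\Delta\subset H$ the set of cycles
which vanish at a node in $U$, and $M$ their span, see (1.1). The
Picard-Lefschetz transformations
$$
T_{\delta}(x)=x-\delta\,h(\delta,x)\qquad(\delta\in\Delta)
$$
generate a normal subgroup $\Gamma^{\van}$ of $\Gamma$, and
$\Gamma^{\van}=\Gamma$ if $U=Y$. Consider the group
$$
\aligned
&\cH=\{(v,a)\in H\times R: a+\ep\bar a=h(v,v)\},\\
&(v,a)(v',a')=(v+v',\,a+a'+h(v,v')),
\endaligned
$$
and its central subgroup $\cZ=\{(0,r-\ep\bar r):r\in R\}$. Let $\cQ$
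be the subgroup generated by $\cZ$ and the $(\delta,1)$ for
$\delta\in\Delta$. It projects onto $M$, and plays the role of a
quadratic refinement of $h$. For $u\in H$ and $(v,a)\in\cH$ with
$h(u,u)=h(u,v)=0$, the Eichler transformation is
$$
E(u,v,a)(x)=x+v\,h(u,x)-\ep u\bigl(h(v,x)+a\,h(u,x)\bigr).
$$
We call $e,f$ a hyperbolic pair if $h(e,e)=h(f,f)=0$ and $h(e,f)=1$.

\head{0.4.~Theorem.}
{\it If $d\ge5$, there is a hyperbolic pair $e,f$ in $M$ such that
$\Gamma^{\van}$ is the group generated by $T_{e+f}$ and by the
$E(e,v,a)$, $E(f,v,a)$, where $(v,a)$ runs over all the elements of
$\cQ$ with $v$ orthogonal to $e,f$.}

\medskip
Thus $\Gamma^{\van}$ is an elementary unitary group, enlarged by one
transformation of the hyperbolic plane, as in surgery theory
\cite{Wa}. No condition is imposed on $\pi$. For $\pi=1$ this is
essentially the theorem of Ebeling and Janssen. (On a simply connected
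surface the monodromy of a sufficiently ample linear system is even
known in the mapping class group, by I.~Banerjee and N.~Salter
\cite{BS}.)

As in \cite{Be}, we start from a section having an isolated
singularity with a large Milnor lattice. Its local monodromy gives
Eichler transformations with coefficients in $\bZ$. We then keep a
smaller singularity fixed, and move a node along loops in $U$. Since
Eichler transformations compose additively, this gives coefficients in
the whole ring $R$. So it is the algebra spanned by the monodromy of
$L$ which matters, and thinness has no effect. A pencil joining the two
singularities allows us to pass from the Milnor lattice to all of $M$.
Theorem (0.3) then follows from the theorem of Raghunathan and
Venkataramana on unipotent generators, used as in \cite{Ve2}.

Since Theorem (0.4) is exact, it can be reduced modulo any prime. For
odd primes we get

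\head{0.5.~Corollary.}
{\it Let $k$ be a finite field of odd characteristic, and $L$ a
nonzero finite dimensional representation of $\pi$ over $k$ with an
invariant nondegenerate symmetric or alternating form. Assume that
$R\to\End_{k}(L)$ is surjective and $d\ge5$. Let $V$ be the quotient of
$M\otimes_{R}L$ by the radical of its intersection form. Then the
monodromy group of $V$ contains $\Sp(V)$ if this form is alternating,
and $\Omega(V)$ if it is symmetric.}

\medskip
Sect.~1 collects what we need on vanishing cycles, Eichler
transformations and local monodromy. The geometric constructions are
in Sect.~2. We prove Theorem (0.4) in Sect.~3, and deduce Theorem (0.3)
and Corollary (0.5) in Sect.~4.

\medskip
From now on $d\ge5$. Homology has integral coefficients unless others
are indicated. The transformation $T_{v}$ is defined by the above
formula whenever $(v,1)\in\cH$.

\sect{1. Vanishing Cycles on the Universal Cover}
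This section fixes the notation, and recalls the known results on the
monodromy of an isolated singularity.

\head{1.1.~The family of sections.}
Let $S_{j}$ be the space of forms of degree $j$ on $\bP^{N}$. Put
$S=S_{d}$ and $X_{s}=Y\cap\{s=0\}$ for $s\in S$. Choose an algebraic
Whitney stratification of $Y$ with open stratum $U$, and let
$S^{\circ}\subset S$ be the Zariski open set of forms whose restriction
to each stratum vanishes transversally. Let $\tU$ be the universal
cover of $U$, on which $\pi$ acts on the right, and $\tX_{s}$ the
inverse image of $X_{s}\cap U$. By Thom's isotopy lemma the
$H_{m}(\tX_{s})$ form a local system of $R$-modules on $S^{\circ}$,
which descends to $S^{\circ}/\bC^{*}$. Its stalk at a base point $b$ is
$H$, and its monodromy group is $\Gamma$. The choice of $b$ does not
affect the theorems, and will be made in (2.4). We define
$$
h(x,y)=\pm\sum_{\gamma\in\pi}\langle x\gamma,y\rangle\,\gamma,
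$$
where $\langle\,,\rangle$ is the intersection number and the sign is
fixed below. Then
$$
h(xr,yr')=\bar r\,h(x,y)\,r',\qquad h(y,x)=\ep\,\overline{h(x,y)}.
$$

Let $D=S\setminus S^{\circ}$, and let $D_{U}\subset D$ be the closure
of the set of $s$ such that $X_{s}$ is singular at a point of $U$. It
is irreducible, being dominated by a vector bundle over $U$. The forms
of degree $d$ generate the $2$-jets at one point and the $1$-jets at
two distinct points. Hence $D_{U}$ is a hypersurface, and its general
member has one node in $U$ and is transversal to the strata elsewhere.

Transport the vanishing sphere of such a node to $X_{b}$ along a path
in $S^{\circ}$, orient it, and lift it to $\tX_{b}$, using a lift of a
small ball around the node. The classes so obtained form the set
$\Delta$. The monodromy around $D_{U}$ is a Dehn twist, which lifts to
the twists in all the disjoint lifts of the sphere. By the
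Picard-Lefschetz formula it acts on $H$ as $T_{\delta}$ for a suitable
sign in the definition of $h$, depending only on $m$, and
$h(\delta,\delta)=1+\ep$.

Since $D_{U}$ is irreducible, its meridians are conjugate. So for any
one $\delta\in\Delta$ we have
$$
\Delta=\{\pm g(\delta)\gamma: g\in\Gamma,\ \gamma\in\pi\}.
\leqno(1.1.1)
$$
As $T_{\pm\delta\gamma}=T_{\delta}$, the $T_{\delta}$ form one
conjugacy class of $\Gamma$. If $U=Y$, then $D=D_{U}$ and the meridians
generate $\pi_{1}(S^{\circ})$, so that $\Gamma^{\van}=\Gamma$.

\head{1.2.~Eichler transformations.}
These go back to \cite{Ei}. The use of a subgroup of $\cH$ as a
quadratic refinement follows Petrov \cite{Pe}. An isometry $g$ of $H$
acts on $\cH$ by $g(v,a)=(gv,a)$. For $r\in R$ put
$$
(v,a)*r=(vr,\bar rar).
$$
For $r\in\pm\pi$ this is an automorphism of $\cH$. The subgroup $\cQ$
is stable under $\Gamma$ and $\pm\pi$. Substitution in the definition
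shows that $E(u,v,a)$ is an isometry, and that
$$
\aligned
E(u,v,a)\,E(u,v',a')&=E(u,\,v+v',\,a+a'+h(v,v')),\\
g\,E(u,v,a)\,g^{-1}&=E(gu,gv,a),\\
E(u\gamma^{-1},v,a)&=E(u,v\gamma,\gamma^{-1}a\gamma)
\qquad(\gamma\in\pm\pi).
\endaligned
\leqno(1.2.1)
$$
If $e,f$ is a hyperbolic pair, then $H$ is the direct sum of the free
module $eR\oplus fR$ and its orthogonal complement. For $v$ in this
complement with $(v,1)\in\cH$, we have
$$
\aligned
&T_{e+f}(f)=-e,\qquad E(e,v,\ep)(e+f)=v+f,\\
&T_{v}=E(f,v,1)\,T_{v+f}.
\endaligned
\leqno(1.2.2)
$$
The first two are immediate. For the third, put $p=h(f,x)$, $r=h(v,x)$
and $y=T_{v+f}(x)=x-(v+f)(r+p)$. Then $h(f,y)=p$ and
$h(v,y)+p=-\ep(r+p)$. Hence $E(f,v,1)(y)=y+vp+f(r+p)=x-vr$.

\head{1.3.~Lemma.}
{\it Let $\cP$ be a subgroup of $\cH$ which contains $\cZ$ and is stable
under $\pi$. If $(\delta,1)\in\cP$, then $T_{\delta}\cP=\cP$.}

\pf
Modulo $\cZ$, the map $r\mapsto(\delta,1)*r$ is a homomorphism from the
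additive group of $R$, because
$$
(\delta,1)*(r+r')=((\delta,1)*r)\,((\delta,1)*r')\,(0,c-\ep\bar c),
\qquad c=\bar r'r.
$$
Since $\pi$ generates this additive group, $(\delta r,\bar rr)\in\cP$
for all $r\in R$. Let $(x,a)\in\cP$ and $p=h(\delta,x)$. We have
$T_{\delta}^{-1}(x)=x-\ep\delta p$, and
$$
\aligned
(x,a)(-\delta p,\bar pp)&=(T_{\delta}x,\,a+\bar pp-\ep\bar pp),\\
(x,a)(-\ep\delta p,\bar pp)&=(T_{\delta}^{-1}x,\,a).
\endaligned
$$
As $(0,\bar pp-\ep\bar pp)\in\cZ$, both $(T_{\delta}x,a)$ and
$(T_{\delta}^{-1}x,a)$ lie in $\cP$. \qed

\head{1.4.~A singular section.}
Take $o\in U$ and linear forms $l_{0},\dots,l_{n}$ such that
$l_{0}(o)\ne0$ and the $x_{i}=l_{i}/l_{0}$ $(1\le i\le n)$ are local
coordinates centered at $o$. On $U\setminus\{l_{0}=0\}$ we regard
$s\in S$ as the function $s/l_{0}^{d}$. In this way a polynomial of
degree $\le d$ in the $x_{i}$ is an element of $S$. Put
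$$
\psi=x_{1}^{5}+x_{2}^{4}+\cdots+x_{n}^{4}.
$$
Let $B\subset U$ be a closed Milnor ball for $\psi$ at $o$, and fix a
lift of $B$ to $\tU$. Let $\cN\subset S$ be a sufficiently small open
ball with center $\psi$. In particular $X_{s}$ is transversal to
$\partial B$ for $s\in\cN$. The singularities of $X_{\psi}$ outside $B$
will play no role.

For $b\in\cN\cap S^{\circ}$, the group $\Lambda=H_{m}(X_{b}\cap B)$ is
the Milnor lattice of $\psi$, of rank $4\cdot3^{m}$. The eigenvalues of
the classical monodromy are products of a primitive fifth root of unity
and a fourth root of unity. Hence the intersection form on $\Lambda$ is
nondegenerate, and its discriminant is a power of $5$ up to sign. The
lifts of $B$ are disjoint, so that $h$ pulls back to this integral form,
up to the sign chosen in (1.1). Thus we may regard $\Lambda$ as a
subgroup of $H$.

We recall some standard facts, see \cite{AGV}, \cite{Eb2}. As $S$
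contains the affine linear functions of the $x_{i}$, the ball $\cN$
contains morsifications of $\psi$. The cycles which vanish at a node in
$B$ along a path in $\cN$ are the vanishing cycles of the singularity.
We denote their set by $\Delta_{\psi}$. The paths can be moved off the
rest of $D$, so $\Delta_{\psi}\subset\Delta$. The set $\Delta_{\psi}$
spans $\Lambda$, and for each $\delta\in\Delta_{\psi}$ there is
$w\in\Lambda$ with $h(w,\delta)=1$. There is a function
$q:\Lambda\to\bZ/(1-\ep)\bZ$ such that
$$
q(v+w)=q(v)+q(w)+h(v,w),\qquad q(\delta)=1\ \text{ for }
\delta\in\Delta_{\psi}.
$$
For $\ep=1$ it is $h(v,v)/2$.

\medskip
The next theorem is due to Ebeling for $\ep=1$, and to Chmutov and
Janssen for $\ep=-1$. The exceptions in their results (the hyperbolic
singularities $T_{p,q,r}$ in the first case, and $A_{k}$, $D_{k}$ in
the second) have multiplicity at most $3$, and do not include $\psi$.

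\head{1.5.~Theorem} (\cite{Ch}, \cite{Eb1}, \cite{Ja}).
{\it The $T_{\delta}|_{\Lambda}$ for $\delta\in\Delta_{\psi}$ generate
the group of the isometries of $\Lambda$ which preserve $q$, act
trivially on $\Lambda^{*}/\Lambda$, and have real spinor norm $1$ in
the case $\ep=1$. Here the spinor norm is normalized to be $1$ on the
reflections in the vectors with $h(v,v)>0$.}

\head{1.6.~Corollary.}
{\it Let $u,v\in\Lambda$. If $q(v)=1$, then $T_{v}\in\Gamma^{\van}$. If
$q(u)=0$, $h(u,v)=0$, and $a$ is an integer representing $q(v)$, then
$E(u,v,a)\in\Gamma^{\van}$.}

\pf
Let $g$ be one of these transformations. It preserves $\Lambda$, and
$g-1$ maps $\Lambda^{*}$ into $\Lambda$. For $x\in\Lambda$, the
difference $q(gx)-q(x)$ is $(1-\ep)h(v,x)^{2}$ in the first case and
$(\ep-1)h(u,x)h(v,x)$ in the second, so it vanishes. If $\ep=1$, the
spinor norm is $1$, since $g$ is either a reflection with $h(v,v)=2$ or
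unipotent. By Theorem (1.5), $g$ agrees on $\Lambda$ with a product $g'$
of transformations $T_{\delta}^{\pm1}$ with $\delta\in\Delta_{\psi}$.

Let $(v_{i})$ be a basis of $\Lambda$. On $H$, both $g$ and $g'$ have
the form
$$
x\mapsto x+\sum_{i,j}v_{i}\,c_{ij}\,h(v_{j},x)\qquad(c_{ij}\in\bZ).
$$
Since $\Lambda$ is nondegenerate, the $c_{ij}$ are determined by the
restriction to $\Lambda$. So $g=g'$ on $H$. \qed

\sect{2. Sections with a Fixed Singular Point}
Here we construct a sublattice of $\Lambda$ whose pointwise stabilizer
in $\Gamma$ is large. It comes from a singularity at $o$ which is milder
than that of $\psi$.

\head{2.1.~Splitting off a node.}
Choose $c,c'>0$ with $4^{4}c^{5}/5^{5}=3^{3}m\,c'^{\,4}/4^{4}$, and put
$$
\varphi=c\,x_{1}^{4}+c'(x_{2}^{3}+\cdots+x_{n}^{3}),\qquad
y_{0}=(-4c/5,-3c'/4,\dots,-3c'/4).
$$
We take $c,c'$ so small that $\varphi+\psi\in\cN$ and $y_{0}$ is an
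interior point of $B$. The function $\varphi+\psi$ is a sum of
polynomials in one variable. It has a nondegenerate critical point at
$y_{0}$, and the critical value is $0$ by the choice of $c,c'$. So
$X_{\varphi+\psi}$ has a node at $y_{0}$. Set
$$
U'=U\setminus\{l_{0}l_{2}=0\},\qquad
F=\varphi+\bC\psi+l_{2}^{4}S_{d-4}\subset S.
$$
Then $y_{0}\in U'$, and $F$ is an affine space containing
$\varphi+\psi$.

\head{2.2.~Lemma.}
{\it Let $I$ be the set of $(s,y)\in F\times U'$ such that $X_{s}$ has
a node at $y$. Then
$\pi_{1}(I,(\varphi+\psi,y_{0}))\to\pi_{1}(U,y_{0})$ is surjective.}

\pf
At $y\in U'$ the form $l_{2}$ does not vanish, and $S_{d-4}$ generates
the $1$-jets because $d\ge5$. Hence the pairs $(s,y)\in F\times U'$
with $s(y)=0$ and $ds(y)=0$ form a bundle $J$ of affine spaces over
$U'$. The set $I$ is Zariski open in $J$, and is nonempty by (2.1). The
inclusion of a nonempty Zariski open set in a smooth connected variety
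is surjective on fundamental groups. We apply this to $I\subset J$ and
to $U'\subset U$, and use $\pi_{1}(J)=\pi_{1}(U')$. \qed

\head{2.3.~Lemma.}
{\it Let $K\subset F$ be compact. There is a closed ellipsoid
$B_{0}\subset B$ with center $o$ such that $o$ is the only critical
point in $B_{0}$ of each $s\in K$, and such that, for all sufficiently
small $\eta>0$ and all $s\in K$, the section $X_{s-\eta}$ is smooth in
$B_{0}$ and transversal to $\partial B_{0}$.}

\pf
Give $x_{1}$ the weight $3$ and the other $x_{i}$ the weight $4$. Then
$\varphi$ is homogeneous of weight $12$, and for $s\in F$ all the terms
of the Taylor series of $s-\varphi$ have weight $\ge15$. So the
functions
$$
s_{\rho}(x)=\rho^{-12}s(\rho^{3}x_{1},\rho^{4}x_{2},\dots,\rho^{4}x_{n})
$$
converge to $\varphi$ with their derivatives on the closed unit ball as
$\rho\to0$, uniformly for $s\in K$. The function $\varphi$ has no
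critical point on the unit sphere, and its zero set is transversal to
this sphere. Hence the same holds for $s_{\rho}$ if $s\in K$ and
$0<\rho\le\rho_{0}$, with $\rho_{0}$ small.

Let $B_{0}$ be the image of the unit ball under the scaling with
$\rho=\rho_{0}$. The images of the sphere for $0<\rho\le\rho_{0}$ cover
$B_{0}\setminus\{o\}$, which gives the first assertion. The smoothness
follows since $s(o)=0$. The transversality holds for $\eta=0$, and
persists for small $\eta$ by compactness. \qed

\head{2.4.~The base point.}
The group $\pi$ is finitely generated. By Lemma (2.2) we can choose
finitely many loops $(s_{t},y_{t})$ in $I$, based at
$(\varphi+\psi,y_{0})$, such that the loops $y_{t}$ generate
$\pi_{1}(U,y_{0})$. Let $K\subset F$ be a compact convex set containing
all the $s_{t}$, and also $\varphi+z\psi$ for $|z|\le2$. Take $B_{0}$
as in Lemma (2.3). Then $y_{t}\notin B_{0}$, since $y_{t}$ is a critical
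point of $s_{t}$ different from $o$.

Next take $\eta>0$ sufficiently small. Let $\cN_{0}$ be a convex open
neighborhood of $K-\eta$ in $S$ whose members are smooth in $B_{0}$ and
transversal to $\partial B_{0}$. Finally take $b\in S^{\circ}$
sufficiently near $\varphi+\psi-\eta$. In particular
$b\in\cN\cap\cN_{0}$.

Let $\Lambda_{0}\subset\Lambda$ be the image of
$H_{m}(X_{b}\cap B_{0})$, and $\Gamma_{0}\subset\Gamma$ the subgroup
fixing every element of $\Lambda_{0}$. The $X_{s}\cap B_{0}$ form a
fiber bundle over the contractible set $\cN_{0}$. Therefore
$$
\text{every loop in $\cN_{0}\cap S^{\circ}$ acts by an element of
$\Gamma_{0}$.}
\leqno(2.4.1)
$$
Let $\delta_{1}\in\Delta_{\psi}$ be the vanishing cycle of the node
$y_{0}$. It is supported near $y_{0}$, and hence is orthogonal to
$\Lambda_{0}$.

\head{2.5.~Proposition.}
{\it With these choices the following hold.

\smallskip\noindent
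{\rm (a)} The lattice $\Lambda_{0}$ contains two mutually orthogonal
hyperbolic pairs $e,f$ and $e',f'$, and $q$ vanishes on these four
vectors.

\smallskip\noindent
{\rm (b)} For each $\gamma\in\pi$ there is $g\in\Gamma_{0}$ with
$g(\delta_{1})=\pm\delta_{1}\gamma$.

\smallskip\noindent
{\rm (c)} The group $\Gamma$ is generated by $\Gamma_{0}$ and the
$T_{\delta}$ for $\delta\in\Delta_{\psi}$.}

\pf
(a) Since $b$ is near $\varphi+\psi$, the set $X_{b}\cap B_{0}$ contains
a Milnor fiber of the germ of $\varphi+\psi$ at $o$. Adding small
multiples of squares, we deform this germ to a suspension of
$x_{1}^{4}+x_{2}^{3}$ (type $E_{6}$) if $m$ is odd, and to a suspension
of $x_{1}^{4}+x_{2}^{3}+x_{3}^{3}$ (type $U_{12}$) if $m$ is even. So
$\Lambda_{0}$ contains the corresponding Milnor lattice, which is
nondegenerate.

The symmetric Milnor lattice of $U_{12}$ contains the orthogonal sum of
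two unimodular hyperbolic planes, see \cite{Be}, \cite{Eb1}. This
settles the case of even $m$. The alternating Milnor lattice of $E_{6}$
is unimodular of rank $6$. By Arf's classification, its reduction modulo
$2$ has a symplectic basis such that $q$ vanishes on the first two
pairs. This basis lifts to an integral symplectic basis, because
$\Sp_{6}(\bZ)\to\Sp_{6}(\bZ/2)$ is surjective.

(b) The elements of $\Gamma_{0}$ are $R$-linear, so the $\gamma$ having
the stated property form a subgroup. It is therefore enough to treat the
loops $(s_{t},y_{t})$ of (2.4). By compactness there are Milnor balls
$C_{t}$ for $s_{t}$ at $y_{t}$ which vary continuously with $t$. For
$\eta$ small, the $X_{s_{t}-\eta}\cap C_{t}$ form a locally trivial
family of Milnor fibers of a node. This remains true if the loop
$s_{t}-\eta$ is replaced by a sufficiently close loop in
$\cN_{0}\cap S^{\circ}$ based at $b$. Such a loop exists since $D$ has
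real codimension $\ge2$.

Its monodromy $g$ is in $\Gamma_{0}$ by (2.4.1). Along the loop,
$\delta_{1}$ remains a generator of the middle homology of the Milnor
fiber in a continuously varying lift of $C_{t}$. The final lift is the
translate of the initial one by the deck transformation $\gamma$ defined
by the loop $y_{t}$. So $g(\delta_{1})=\pm\delta_{1}\gamma$.

(c) Take a general $\psi'\in S$ near $\psi$, and put $\varphi'=b-\psi'$,
which is near $\varphi-\eta$. The pencil $\varphi'+z\psi'$
$(z\in\bP^{1})$ is a general line through $b$, and $b$ corresponds to
$z=1$. Let $\Sigma$ be the finite set of its points in $D$. By Zariski's
theorem, $\pi_{1}(\bP^{1}\setminus\Sigma,1)$ surjects onto
$\pi_{1}(S^{\circ}/\bC^{*})$.

Recall that $K$ contains $\varphi+z\psi$ for $|z|\le2$, and that $\cN$
is an open ball with center $\psi$ containing $\psi+\varphi$. Hence, for
some small $\kappa>0$,
$$
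\varphi'+z\psi'\in\cN_{0}\ \text{ if }|z|<1+\kappa,\qquad
\psi'+z^{-1}\varphi'\in\cN\ \text{ if }1-\kappa<|z|\le\infty.
$$
These two disks cover $\bP^{1}$, and their intersection minus $\Sigma$
is connected. By van Kampen's theorem, $\Gamma$ is generated by the
loops lying in one of them. Those in the first disk act by elements of
$\Gamma_{0}$, see (2.4.1). The loops in the second are generated by the
meridians, in this disk, of the points $s\in\Sigma$. If $X_{s}$ is
smooth in $B$, such a meridian fixes $\Lambda$ pointwise. Otherwise $s$
is a general point of $D_{U}$ whose node is in $B$, and the meridian
acts as $T_{\delta}$ with $\delta\in\Delta_{\psi}$. \qed

\sect{3. The Elementary Unitary Group}
The rest of the proof of Theorem (0.4) is algebraic. From the geometry
it uses only (1.1.1), the properties of $\Lambda$ in (1.4) and (1.6),
and Proposition (2.5).

\head{3.1.~Notation.}
Fix $e,f,e',f'$ as in Proposition (2.5). They lie in $M$, because
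$\Delta_{\psi}$ spans $\Lambda$. Let $H_{1}$ be the orthogonal
complement of $e,f$ in $H$, and $H_{2}$ that of $e,f,e',f'$. Put
$$
\aligned
\cQ_{1}&=\{(v,a)\in\cQ:v\in H_{1}\},\\
\cA&=\{(v,a)\in\cH:v\in H_{1},\ E(e,v,a)\in\Gamma^{\van}\}.
\endaligned
$$
By (1.2.1), $\cA$ is a subgroup of $\cH$. It is stable under
$\Gamma_{0}$, since $\Gamma^{\van}$ is normal in $\Gamma$. Let $G$ be
the group generated by $T_{e+f}$ and the $E(e,v,a)$, $E(f,v,a)$ for
$(v,a)\in\cQ_{1}$. We have to show $G=\Gamma^{\van}$.

\head{3.2.~Lemma.}
{\it We have $E(u,u'r,0)\in\Gamma^{\van}$ for $u\in\{e,f\}$,
$u'\in\{e',f'\}$ and $r\in R$.}

\pf
By Corollary (1.6), $E(u,\pm\delta_{1},1)\in\Gamma^{\van}$. Conjugating
by the elements in Proposition (2.5)(b), we get
$E(u,\delta_{1}\gamma,1)\in\Gamma^{\van}$ for all $\gamma\in\pi$.

Choose $w\in\Lambda$ with $h(w,\delta_{1})=-\ep$. Since
$\delta_{1}\in H_{2}$, we may replace $w$ by its projection to
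$\Lambda\cap H_{2}$. Let $g=E(u',w,a)$, where $a$ represents $q(w)$.
Then $g\in\Gamma^{\van}$ by Corollary (1.6), and $g(u)=u$,
$g(\delta_{1})=\delta_{1}+u'$. Hence $\Gamma^{\van}$ contains
$$
g\,E(u,\delta_{1}\gamma,1)\,g^{-1}
=E(u,\delta_{1}\gamma+u'\gamma,1)
=E(u,\delta_{1}\gamma,1)\,E(u,u'\gamma,0).
$$
This proves the assertion for $r=\gamma$. The general case follows
because $r\mapsto E(u,u'r,0)$ is additive. \qed

\head{3.3.~Lemma.}
{\it The group $\cA$ contains $\cZ$, and is stable under $\pi$.}

\pf
By Lemma (3.2), $\cA$ contains $(e'r,0)$ and $(f'r,0)$ for $r\in R$. The
first assertion follows from
$$
(e',0)(f'r,0)=(e'+f'r,\,r),\qquad (f'r,0)(e',0)=(e'+f'r,\,\ep\bar r).
$$
Every element of $\cA$ is a product $(e'r,0)(f'r',0)(v,a)$ with
$(v,a)\in\cA$ and $v\in H_{2}$. So for the second assertion it suffices
to show $(v,a)*\gamma\in\cA$ for such $(v,a)$.

The transformations $E(f,e'r,0)$ and $E(e,f'r,0)$ are the identity on
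$H_{2}$, and they send the pair $(e,e')$ respectively to
$$
(e+\ep e'r,\ e'),\qquad (e,\ e'-e\bar r).
$$
Thus they induce all the elementary matrices on $eR\oplus e'R$. By
Whitehead's lemma, the diagonal matrix with entries $\gamma^{-1},\gamma$
is a product of elementary matrices. Hence there is $g\in\Gamma^{\van}$
which is the identity on $H_{2}$ and satisfies $g(e)=e\gamma^{-1}$. By
(1.2.1),
$$
g\,E(e,v,a)\,g^{-1}=E(e\gamma^{-1},v,a)=E(e,v\gamma,\gamma^{-1}a\gamma),
$$
as required. \qed

\head{3.4.~Proposition.}
{\it We have $G\subset\Gamma^{\van}$.}

\pf
Let $\cP$ be the set of the products
$$
(ex,0)(fy,0)(v,a)=(ex+fy+v,\ \bar xy+a)\qquad(x,y\in R,\ (v,a)\in\cA).
$$
The elements of $\cA$ commute with $(ex,0)$ and $(fy,0)$, and the
commutator of the last two is in $\cZ\subset\cA$. So $\cP$ is a subgroup
of $\cH$. It contains $\cZ$, and it is stable under $\pi$ by Lemma (3.3)
and under $\Gamma_{0}$ by (3.1).

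Let $\delta\in\Delta_{\psi}$, and write $\delta=ex+fy+v$ with
$x,y\in\bZ$ and $v\in\Lambda\cap H_{1}$. Then $1-xy$ represents $q(v)$,
so that $(v,1-xy)\in\cA$ by Corollary (1.6). Hence $(\delta,1)\in\cP$,
and $\cP$ is stable under $T_{\delta}^{\pm1}$ by Lemma (1.3).

By Proposition (2.5)(c), $\cP$ is now stable under $\Gamma$. It contains
$(\pm\delta_{1},1)$, and therefore $(\delta,1)$ for all
$\delta\in\Delta$ by (1.1.1). Thus $\cQ\subset\cP$. An element of $\cP$
whose first component is in $H_{1}$ belongs to $\cA$, so we get
$\cQ_{1}\subset\cA$.

Finally $T_{e+f}\in\Gamma^{\van}$ by Corollary (1.6). For
$(v,a)\in\cQ_{1}$ we have $(-v,a)\in\cQ_{1}$, and
$E(f,v,a)=T_{e+f}^{-1}\,E(e,-v,a)\,T_{e+f}$ by (1.2.1) and (1.2.2). So
all the generators of $G$ are in $\Gamma^{\van}$. \qed

\head{3.5.~Proof of Theorem (0.4).}
We claim that $T_{\delta}\in G$ for $\delta\in\Delta_{\psi}$. Granting
this, $G$ is normal in $\Gamma$ by Proposition (2.5)(c), since
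$\Gamma_{0}$ permutes its generators. It then contains the whole
conjugacy class of the $T_{\delta}$, and $G=\Gamma^{\van}$ by
Proposition (3.4).

To prove the claim, note that a product of elements
$(\delta,1)^{\pm1}$ with $\delta\in\Delta_{\psi}$ is a pair $(v,a)$,
where $v\in\Lambda$ and $a$ is an integer representing $q(v)$. Since
$\Delta_{\psi}$ spans $\Lambda$ and $(0,1-\ep)\in\cZ$, all such pairs
belong to $\cQ$. In particular $(e',0),(f',0)\in\cQ_{1}$. So $G$
contains the following transformations for $j\in\bZ$. We list their
effect on the coordinates of a vector $ex+fy+e'x'+f'y'+v$ of $\Lambda$,
with $v\in H_{2}$:
$$
\begin{array}{lll}
E(e,f'j,0):&x\mapsto x-jx',&y'\mapsto y'+jy,\\
E(f,f'j,0):&y\mapsto y-jx',&y'\mapsto y'+\ep jx,\\
E(f,e'j,0):&x'\mapsto x'+\ep jx,&y\mapsto y-\ep jy',\\
E(e,e'j,0):&x'\mapsto x'+jy,&x\mapsto x-\ep jy'.
\end{array}
$$
Every orbit of the group they generate contains a vector with $x=y=0$.
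Indeed, if $x$ or $y$ is nonzero, the orbit contains a vector with
$x'\ne0$. Choose one with $|x'|>0$ minimal. By the first two
transformations we can arrange $0\le x,y<|x'|$. If $x$ or $y$ were still
nonzero, one of the last two would give a smaller nonzero value of
$|x'|$.

Thus for $\delta\in\Delta_{\psi}$ there is $g\in G$ with
$v:=g(\delta)\in H_{1}$. Since $G\subset\Gamma$, we have
$(v,1)\in\cQ_{1}$, and also $(v,\ep)\in\cQ_{1}$. By (1.2.2),
$$
g\,T_{\delta}\,g^{-1}=T_{v}
=E(f,v,1)\,E(e,v,\ep)\,T_{e+f}\,E(e,v,\ep)^{-1}\in G.
$$
The claim follows, and Theorem (0.4) is proved. \qed

\sect{4. Local Coefficients and Arithmeticity}
We now specialize Theorem (0.4) to a local system. The Radon transform
is used to show that nothing is lost by considering only the nodes in
$U$.

\head{4.1.~Change of coefficients.}
Let $k$ be $\bQ$ or a finite field of odd characteristic. Let $L\ne0$ be
a semisimple $k$-local system on $U$ with a nondegenerate symmetric or
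alternating form $\Psi$. We also write $L$ for its stalk, which is a left
$R$-module. The image $A$ of $k[\pi]$ in $\End_{k}(L)$ is a semisimple
algebra. Adjunction for $\Psi$ is an involution of $A$ compatible with
that of $R$.

Under the natural map $M\otimes_{R}L\to H_{m}(X_{b}\cap U,L)$, the
intersection form pulls back, up to sign, to
$$
(x\otimes\lambda,\ y\otimes\mu)\mapsto\Psi(\lambda,h(x,y)\mu).
\leqno(4.1.1)
$$
Let $V$ be the quotient of $M\otimes_{R}L$ by the radical of this form.
It is finite dimensional. Let $M_{A}$ be the quotient of $M\otimes_{R}A$
by the radical of the $A$-valued form induced by $h$. Over a semisimple
algebra the tensor product of nondegenerate forms is nondegenerate, so
that $V=M_{A}\otimes_{A}L$. As $L$ is a faithful $A$-module, the unitary
group ${\rm U}(M_{A})$ is a closed algebraic subgroup of $\GL(V)$. The
action of $\Gamma$ on $V$ factors through it.

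The stabilizers of $eA$ and $fA$ define opposite parabolic subgroups.
Let $\boN^{+},\boN^{-}$ be their unipotent radicals. The group
$\boN^{+}(k)$ consists of the $E(e,v,a)$, where $v\in M_{A}$ is
orthogonal to $e,f$, and $a\in A$ satisfies $a+\ep\bar a=h(v,v)$. So we
have an extension
$$
0\to\{a\in A:a+\ep\bar a=0\}\to\boN^{+}(k)\to(eA\oplus fA)^{\bot}\to0,
\leqno(4.1.2)
$$
and similarly for $\boN^{-}$. The group $\cQ_{1}$ maps to $\boN^{+}(k)$.
Its image in the last term is that of $M\cap H_{1}$, and spans this term
over $k$. The image of $\cZ$ spans the first term, because
$a=(a-\ep\bar a)/2$ there.

\head{4.2.~Proposition.}
{\it Let $L$ be as in Theorem {\rm (0.3)}. Then $\IH^{m}(X_{b},L)$ is
the direct sum of $V$ and a trivial representation of
$\pi_{1}(S^{\circ})$.}

\pf
By Saito \cite{Sa}, the $\IH^{m}(X_{s},L)$ underlie a polarizable
variation of Hodge structure on $S^{\circ}$. It has a lattice given by
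integral intersection cohomology. By Deligne \cite[4.2]{De}, the
monodromy representation of such a variation is semisimple. This applies
also to $L$, so that (4.1) is available with $\Psi$ a polarization. Let
$V'$ be the sum of the nontrivial irreducible subrepresentations of
$\IH^{m}(X_{b},L)$. It is the orthogonal complement of the invariants,
and the intersection form is nondegenerate on it.

Let $W$ be the image of the equivariant map
$$
M\otimes_{R}L\to H_{m}(X_{b}\cap U,L)=H^{m}_{c}(X_{b}\cap U,L)
\to\IH^{m}(X_{b},L).
$$
This map is compatible with the forms, so it suffices to show $W=V'$.
For $\delta\in\Delta$ there is $x\in M$ with $h(\delta,x)=1$, by (1.1.1)
and (1.4). Then $\delta=x-T_{\delta}x$. So $W$ has no nonzero trivial
quotient, and $W\subset V'$.

Decompose $L\otimes\bC$ into irreducible local systems $L_{j}$. This
decomposes $W\otimes\bC\subset V'\otimes\bC$ into subrepresentations
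$W_{j}\subset V'_{j}$. We have $W_{j}\ne0$, because $e\otimes\lambda$
and $f\otimes\mu$ pair to $\Psi(\lambda,\mu)$ in (4.1.1).

Embed $Y$ in a projective space by the forms of degree $d$. Brylinski's
theorem (\cite{Br}, see also \cite[Ch.~IV]{KW}) says that the zeroth
perverse cohomology of the Radon transform is an equivalence between the
categories of perverse sheaves on this space and on its dual, both taken
modulo the constant perverse sheaves. The intersection complex of $L_{j}$
on $Y$ is simple. Hence its transform has at most one nonconstant simple
factor. Over $S^{\circ}/\bC^{*}$ this transform is, up to shift, the
local system with stalks $\IH^{m}(X_{s},L_{j})$. So $V'_{j}$ is
irreducible, and $W_{j}=V'_{j}$. \qed

\medskip
We use the theorem on unipotent generators in the form stated in
\cite[\S2]{Ve2}.

\head{4.3.~Theorem} (\cite{Ra}, \cite{Ve1}).
{\it Let $\boG$ be an absolutely almost simple group over a number field
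with ring of integers $\cO$. Assume that the sum of its ranks at the
archimedean places is at least $2$. Let $\boN^{+},\boN^{-}$ be the
unipotent radicals of two opposite proper parabolic subgroups defined
over this field. A subgroup of $\boG(\cO)$ which contains subgroups of
finite index of $\boN^{+}(\cO)$ and $\boN^{-}(\cO)$ has finite index in
$\boG(\cO)$.}

\head{4.4.~Proof of Theorem (0.3).}
By Proposition (4.2), $\Gamma_{L}$ is the image of $\Gamma$ in
${\rm U}(M_{A})\subset\GL(V)$. We define integral points using a lattice
in $V$ stable under $\Gamma_{L}$. Let $\boG$ be the derived group of the
identity component of ${\rm U}(M_{A})$.

Write $A$ as the product of its minimal ideals stable under the
involution. Accordingly $\boG=\prod\boG_{i}$, where each $\boG_{i}$ is
the restriction of scalars from a number field of a form of a special
orthogonal, symplectic or special linear group. The module $M_{A}$
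contains the nondegenerate free module $\Lambda\otimes A$ of rank
$\ge12$. Hence these forms are absolutely almost simple. Each has rank
$\ge2$ over its field of definition, because of the two hyperbolic pairs.
The groups $\boN^{\pm}_{i}=\boN^{\pm}\cap\boG_{i}$ are the unipotent
radicals of opposite proper parabolic subgroups of $\boG_{i}$.

By Theorem (0.4) and the remarks after (4.1.2),
$\Gamma_{L}\cap\boN^{\pm}$ is Zariski dense in $\boN^{\pm}$. A Zariski
dense subgroup of the integral points of a unipotent $\bQ$-group has
finite index in them. So $\Gamma_{L}$ contains subgroups of finite index
of $\boN^{\pm}(\bZ)$, and hence of each $\boN_{i}^{\pm}(\bZ)$. By Theorem
(4.3), $\Gamma_{L}\cap\boG_{i}$ has finite index in $\boG_{i}(\bZ)$ for
every $i$. Thus $\Gamma_{L}\cap\boG$ has finite index in $\boG(\bZ)$.

The identity component of the Zariski closure of $\Gamma_{L}$ contains
$\boN^{\pm}$, which generate $\boG$. It is semisimple by
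\cite[4.2.9]{De}, and so it is contained in $\boG$. Hence it equals
$\boG$, and $\Gamma_{L}$ is arithmetic. \qed

\head{4.5.~Proof of Corollary (0.5).}
Here $A=\End_{k}(L)$, and ${\rm U}(M_{A})$ is the full isometry group of
$V$ by Morita equivalence. Since $R\to A$ is surjective, so is
$\cQ_{1}\to\boN^{\pm}(k)$ by (4.1.2). By Theorem (0.4), the monodromy
group contains $\boN^{+}(k)$ and $\boN^{-}(k)$.

If the form on $V$ is symmetric, then $\dim V\ge5$. Indeed, for $\ep=1$
we can use the vectors $e,f,e',f',\delta_{1}$, and for $\ep=-1$ we have
$\dim V\ge4\dim L\ge8$. So in all cases the identity component of the
isometry group is almost simple. The rational points of the unipotent
radicals of two opposite proper parabolic subgroups then generate the
same group as those of all the parabolic $k$-subgroups, see
\cite[6.2]{BoT}. This group is $\Sp(V)$ or $\Omega(V)$. \qed

\head{4.6.~Examples.}
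(i) Let $p:Z\to Y$ be a smooth projective morphism with $Y$ smooth. The
Leray spectral sequence degenerates, and the monodromy on
$H^{j}(p^{-1}(X),\bQ)$ is that on $H^{m}(X,R^{j-m}p_{*}\bQ)$ up to a
trivial summand. So it is arithmetic for every $j$ if $d\ge5$.

(ii) The rank four variation of the mirror quintic family has thin
monodromy \cite{BT}. Let $L$ be its pull-back by a nonconstant rational
function on $Y$. Then the monodromy of $L$ is thin, whereas $\Gamma_{L}$
is arithmetic for $d\ge5$.

(iii) Let $U\subset Y=\bP^{2}$ be the complement of five general lines.
Let $L$ be the sum of the Galois conjugates of the rank one local system
whose local monodromies have exponents $(3,3,5,6,7)/12$, and take $d=1$.
The five intersection points define a birational map from the dual plane
to the moduli space of five ordered points on $\bP^{1}$. So $\Gamma_{L}$
projects onto one of the nonarithmetic lattices of Deligne and Mostow
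\cite{DM} in ${\rm PU}(2,1)$, and is thin. Thus a lower bound on $d$ is
necessary even when $L$ has finite monodromy.

\head{4.7.~Other linear systems.}
The results remain true for the complete linear system of
$\cO_{Y}(5)\otimes\cM$, where $\cM$ is any line bundle generated by its
global sections. Choose a section $\mu$ of $\cM$ with $\mu(o)\ne0$. In
(1.4) we replace $l_{0}^{d}$ by $l_{0}^{5}\mu$. In (2.1) we replace
$S_{d-4}$ by $\mu S_{1}$, and remove the zeros of $\mu$ from $U'$. In
(4.2) we embed $Y$ by the given linear system. The other arguments are
unchanged.

\end{document}
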